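\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,enumitem}
\newcommand{\eps}{\varepsilon}
\newcommand{\vte}{\vartheta}
\newcommand{\vfi}{\varphi}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\p}{\partial}
\newcommand{\mes}{\operatorname{mes}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{dfn}{Definition}
\numberwithin{equation}{section}

\begin{document}
\title{On exponential Fermi acceleration by passages through resonances in smooth Hamiltonian systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider homogeneous Hamiltonian systems that depend periodically on time. At high energy such a system is slow-fast, and passages through resonances destroy its adiabatic invariants. Heuristic arguments and numerics predict that, when the frozen system is not ergodic, the energy grows exponentially, that this is robust, and that it happens for most initial conditions. We prove two results for infinite time and without noise. First, there is an open set of smooth homogeneous Hamiltonians with five degrees of freedom, containing real-analytic ones, each of which accelerates exponentially a set of initial conditions of infinite measure. Second, there is a smooth time-periodic Riemannian metric on the two-torus which accelerates exponentially all initial conditions outside a set of finite measure.
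\end{abstract}

\section{Introduction}

A Hamiltonian system with slowly varying parameters has adiabatic invariants, which restrict its exchange of energy with the driving. These invariants jump when a trajectory passes through a resonance. The jump depends on the phase at the resonance, and an asymptotic formula for this phase was proved by Gao, Neishtadt and Okunev \cite{GNO}. Such formulas serve to model long sequences of passages, and in particular the acceleration of particles. They cannot simply be iterated, because the error made at one passage destroys the prediction of the phase at the next ones. In this paper we follow trajectories through infinitely many passages and prove that their energy grows exponentially.

The natural setting is a homogeneous Hamiltonian that depends periodically on time. The ratio of the driving frequency to the frequency of the particle then tends to zero as the energy grows. Shah, Turaev and Rom-Kedar \cite{STR}, Gelfreich, Rom-Kedar and Turaev \cite{GRT}, and Pereira and Turaev \cite{PT} argued that non-ergodicity of the frozen system typically leads to exponential growth of energy for most initial conditions. Their arguments treat consecutive periods as statistically independent. Individual trajectories with growing energy were constructed by Gelfreich and Turaev \cite{GT}. Exponential acceleration on sets of positive measure was proved by Zhou \cite{Z} and by Karagulyan and Zhou \cite{KZ} for rectangular billiards with moving slits. These systems are discontinuous, and the horizontal motion in them is in exact resonance with the driving. We know of no earlier proof of exponential acceleration on a set of positive measure for an open set of smooth systems of this kind, or outside a set of finite measure for a single smooth one. Theorems \ref{th1} and \ref{th2} provide these two statements.

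Several ingredients come from earlier work. Capture into resonance at a period doubling and the rule for the change of action at a separatrix are classical, see \cite{AKN}. The shift of action by a passing oscillatory domain is the phase displacement acceleration of Symon and Sessler \cite{SS}. Itin and Neishtadt \cite{IN} observed that unlimited acceleration calls for two different resonances. The use of a trapping region in place of independence appears in \cite{Z}. Our Lemma \ref{l_sep} is a qualitative version of Neishtadt's averaging theorem for separatrix crossing \cite{N}. We prove it because we need it for approximate solutions and through bifurcations of the phase portrait.

\medskip
Section \ref{s_out} describes the problem, Section \ref{s_ass} lists the assumptions, and Section \ref{s_res} states the theorems. Sections \ref{s_exp} and \ref{s_pre} contain a normal form and the statements of four lemmas. The theorems are proved in Sections \ref{s_p1} and \ref{s_p2}, and the lemmas in Section \ref{s_pl}.

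\section{Outline of the problem}
\label{s_out}

The phase space is $\R^{2n}\setminus\{0\}$ with the dilations $z\mapsto\sqrt\lambda\,z$, or the cotangent bundle of a closed manifold, without the zero section, with the dilations $p\mapsto\lambda p$. In both cases a dilation multiplies actions by $\lambda$. A function has \emph{degree} $m$ if it is multiplied by $\lambda^m$. We consider positive $C^\infty$ Hamiltonians $H(z,t)$ of degree two and of period $1$ in $t$, with the topology of $C^\infty$ convergence on compact sets. On $\R^{2n}$ they scale like quartic polynomials. On a cotangent bundle the main example is the kinetic energy of a time-periodic Riemannian metric. Measure always means phase volume.

Since $|dH/dt|=|\p H/\p t|\le CH$, solutions exist for all time and their energy grows at most exponentially. We say that a solution is \emph{accelerated at the rate} $\beta>0$ if
\[
\lim_{t\to+\infty}t^{-1}\ln H(z(t),t)=\beta .
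\]
The problem is to find how many solutions can be accelerated, and whether this survives a perturbation of $H$.

Suppose that the actions are of order $R\gg1$, and put $\eps=1/R$. After the dilation by $\eps$ and the change of time $s=t/\eps$ the Hamiltonian becomes $H(z,\eps s)$. We call these variables \emph{rescaled}. The system with a fixed value of $t$ is called \emph{frozen}. Its closed orbits are considered up to dilation.

\section{Formulation of assumptions}
\label{s_ass}

In this section the phase space is $\R^{10}\setminus\{0\}$. A \emph{chart} along a closed orbit $\gamma$ of the frozen system is a set of canonical coordinates $r>0$, $\theta\bmod2\pi$, $w\in\mathbb C^4$ near the cone over $\gamma$, in which this cone is $\{w=0\}$ and the dilations are $(r,\theta,w)\mapsto(\lambda r,\theta,\sqrt\lambda\,w)$. The action $J_j=|w_j|^2/2$ is conjugate to $\arg w_j$.

We call $\gamma$ \emph{elliptic} if its eight transverse multipliers are distinct and lie on the unit circle. By Floquet theory there is then a chart, depending smoothly on parameters, in which
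\begin{equation}
\label{ell}
H=\tfrac12\Omega r^2+\Omega r\sum_{j=1}^4\rho_jJ_j+O(r^{1/2}|w|^3),\qquad \Omega>0 .
\end{equation}
The numbers $\rho_j \bmod 1$ are the \emph{tunes} of $\gamma$. Another choice of such a chart, with the same numbering of the tunes, changes $r$ by $O(|w|^2)$ and $J$ by $O(r^{-1/2}|w|^3)$.

We say that a \emph{doubling} occurs at $t=t_0$ if there is a smooth family of closed orbits, defined for $t$ near $t_0$, with the following properties. Along it there are two-sheeted charts with $\theta \bmod 4\pi$ and $w=(w_1,w_2,w_3,p+ix)$, the sheets being exchanged by $(\theta,x,p)\mapsto(\theta+2\pi,-x,-p)$. In these charts
\begin{equation}
\label{dbl}
H=\tfrac12\Omega r^2+\Omega r\Big(\tfrac12(p^2-\nu x^2)+\sum_{j=1}^3\rho_jJ_j\Big)+O(r^{1/2}|w|^3),
\end{equation}
where $\Omega>0$, $\nu$ and $\rho_j$ are smooth functions of $t$, $\nu(t_0)=0$ and $\nu'(t_0)>0$. At $t=t_0$ we require that $k_1\rho_1+k_2\rho_2+k_3\rho_3\notin\frac12\Z$ for integer vectors with $0<|k|\le N$, and that the coefficient $b$ of $x^4$ in the normal form (\ref{Z}) is positive. Here $|k|=\sum|k_j|$, and $N$ is an absolute constant fixed in Section \ref{s_exp}.

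This is a generic period doubling bifurcation \cite{M}. The orbit is elliptic for $t<t_0$, with fourth tune $\rho_4=\frac12+\sqrt{-\nu}$. For $t>t_0$ there is an elliptic orbit of about twice the period (see Section \ref{s_exp}). We number its tunes so that at $t=t_0$
\begin{equation}
\label{shift}
(\rho_1,\rho_2,\rho_3,\tfrac12)\ \mapsto\ (0,2\rho_1,2\rho_2,2\rho_3).
\end{equation}

We impose the following conditions on $H$.
\begin{enumerate}[label=\Alph*)]
\item There are moments $t_1<t_2<t_1+1$ and, for $t\ne t_1,t_2 \bmod 1$, an elliptic orbit $\gamma_t$ of the frozen system that depends smoothly and $1$-periodically on $t$.
\item Doublings occur at $t_1$ and $t_2$. Before each of them $\gamma_t$ is the original orbit, and after it $\gamma_t$ is the doubled orbit. The tunes $\rho(t)$ are numbered continuously between doublings and according to (\ref{shift}) at doublings.
\item Between doublings the functions $k\cdot\rho(t)+l$, where $k\in\Z^4$, $0<|k|\le4$, $l\in\Z$, have only simple zeros. The zeros with $|k|\le3$ are, up to sign and in the order of their occurrence,
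\begin{align*}
k&=(1,0,0,-2),\ (2,-1,0,0)&&\text{on }(t_1,t_2),\\
k&=(0,0,2,-1),\ (1,0,0,-2)&&\text{on }(t_2,t_1+1).
\end{align*}
\end{enumerate}
Thus the orbit doubles twice during a period and nevertheless returns to itself.

\section{Theorems on exponential acceleration}
\label{s_res}

\begin{theorem}
\label{th1}
(a) The Hamiltonians on $\R^{10}\setminus\{0\}$ that satisfy A)--C) form a non-empty open set.

(b) For each of them there is an open set $T$ of infinite measure such that all solutions starting in $T$, except for a set of finite measure, are accelerated at the rate $\ln16$.
\end{theorem}

\begin{theorem}
\label{th2}
There are a $C^\infty$ Riemannian metric on the two-torus, depending smoothly and $1$-periodically on time, and a number $\beta>0$ such that all solutions of the corresponding Hamiltonian system, except for a set of initial conditions of finite measure, are accelerated at the rate $\beta$.
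\end{theorem}

The metric is given explicitly by (\ref{metric}).

\medskip
{\bf Remark.} The open set in Theorem \ref{th1} contains real-analytic Hamiltonians, because these are dense. No integrability, symmetry or mixing of the frozen system is assumed. The two theorems do not settle the prediction of \cite{PT} for typical systems. The Hamiltonians that we construct for Theorem \ref{th1} are not convex, and $T$ has zero density in the phase space. In Theorem \ref{th2} the frozen systems are integrable, and no stability under perturbation is claimed.

\medskip
Both proofs follow the same scheme. We arrange the resonances so that the outcome of a passage does not depend on the phase in the principal approximation. The only exceptions are solutions that stay for a long time near a saddle. At the scale $R$ they have measure $O(1/R)$, which is summable over dyadic scales. By Liouville's theorem they can be discarded for all periods at once. In Theorem \ref{th1} the particle moves in a thin tube around $\gamma_t$. Each doubling doubles its action $r$, and condition C) keeps the transverse actions small. In Theorem \ref{th2} two resonances act on the plane of actions as two shears, whose product is hyperbolic.

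\section{Expansion near the resonance}
\label{s_exp}

Let a doubling occur at $t_0$. We use rescaled variables, so that $r$ is of order $1$. The passage to a time-dependent chart replaces $H$ by $H+\eps G$, where $G$ is a smooth function of degree one.

Give weight $1$ to the components of $w$ and weight $2$ to $\eps$. Birkhoff's procedure \cite{AKN} removes, up to weight $N$, all terms that depend on $\theta$ or on the arguments of $w_1,w_2,w_3$. Indeed, on such a harmonic the homological operator is the sum of a non-zero scalar $i\Omega r(l/2+k\cdot\rho)$ and of the bracket in $(x,p)$ with $\frac12\Omega r(p^2-\nu x^2)$. The latter is nilpotent at $t_0$, so the operator is invertible for $t$ near $t_0$. The dependence of the generating functions on time produces only terms of higher weight. Each step commutes with the exchange of sheets. The Hamiltonian becomes $Z+O((|w|+\sqrt\eps)^{N+1})$, the first derivatives of the remainder being $O((|w|+\sqrt\eps)^N)$, with
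\begin{equation}
\label{Z}
Z=Z_0+\tfrac12\Omega r(p^2-\nu x^2)+bx^4+Z_1 .
\end{equation}
Here $Z$ is a polynomial in $x,p,J_1,J_2,J_3,\eps$, even in $(x,p)$, with coefficients smooth in $r,t$. The term $Z_0$ does not depend on $x,p$. Each monomial of $Z_1$ has degree at least $2$ in $(x,p)$ and contains some $J_j$ or $\eps$, or has degree $4$ and contains $p$, or has degree at least $6$. The normalising transformation differs from the identity by $O(|w|^2+\eps)$. It differs by $O(\eps)$ from its value at $\eps=0$, which commutes with dilations.

Put
\[
\delta=\eps^{3/8},
\]
and suppose that $J_1,J_2,J_3=O(\delta^2)$. For $\delta^{2/3}\le\zeta\ll1$ let
\begin{equation}
\label{scal}
x=\zeta X,\qquad p=\zeta^2P,\qquad t-t_0=\zeta^2\tau .
\end{equation}
In the time $\zeta s$ the variables $X,P$ of the truncated system have the Hamiltonian
\begin{equation}
\label{pitch}
\zeta^{-4}(Z-Z_0)=h_*+O(\zeta),\qquad
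h_*=\tfrac12\Omega r\,(P^2-\nu'\tau X^2)+bX^4 ,
\end{equation}
and $\tau$ changes with the speed $\eps/\zeta^3$. In $h_*$ the coefficients are taken at $t_0$. The estimate holds with all derivatives on compact sets.

Now put $\eps=0$ and $\zeta=|t-t_0|^{1/2}$. For $t>t_0$ and $J_1=J_2=J_3=0$ the function $Z$ has two symmetric minima, with frequency of small oscillations of order $\zeta$. They give a doubled orbit of the truncated system. Its multipliers are separated from each other and from $1$ by at least ${\rm const}\cdot\zeta$. The implicit function theorem, applied to the Poincar\'e map, gives an elliptic orbit of $H$ at a distance $O(\zeta^{N-C})$. The linearisations along the two orbits agree with the same accuracy. The small tune is positive and of order $\zeta$, and (\ref{shift}) holds.

On both sides of $t_0$ a chart (\ref{ell}) along the elliptic orbit is obtained by a translation, a reparametrisation of $\theta$ and a Floquet transformation. By the separation of the multipliers, these maps, their inverses and their derivatives of any fixed order are $O(\zeta^{-C})$ for $|w|\le\zeta^C$, with $C$ independent of $N$ and $H$. Near $t_0$ the divisors $k\cdot\rho+l$ with $0<|k|\le4$ are at least ${\rm const}\cdot\zeta$ in absolute value.

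Only a fixed number of derivatives of these charts is used below. Hence, for $\zeta\ge\eps^\chi$, their degeneration multiplies error terms by at most $\eps^{-C'\chi}$ with an absolute constant $C'\ge1$. We fix $\chi>0$ with $C'\chi<1/100$, and then an integer $N>30/\chi$.

\section{Preliminary estimates}
\label{s_pre}

\subsection{Estimates for separatrix crossing}

Let $h_*(z,\tau)$, $\tau'\le\tau\le\tau''$, be a smooth Hamiltonian on the plane or on the cylinder. Suppose that $h_*\to+\infty$ uniformly as $z\to\infty$, and that $|\p_\tau h_*|\le C(1+|h_*|)$. A connected component of a level set of $h_*(\cdot,\tau)$ is \emph{regular} if it contains no critical points. It is then a closed curve, and its action is $\frac1{2\pi}\oint p\,dq$.

A component is a \emph{figure eight} if its only critical point is a non-degenerate saddle. It then consists of two loops $\ell_1,\ell_2$ and borders three domains: $G_1$ and $G_2$ are adjacent to $\ell_1$ and $\ell_2$ respectively, and $G_3$ is adjacent to both loops. Let $E$ be the difference between $h_*$ and its value at the saddle, with the sign chosen so that $E<0$ in $G_1\cup G_2$. The numbers
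\[
\Theta_i=-\oint_{\ell_i}\frac{\p E}{\p\tau}\,ds\quad(i=1,2),\qquad \Theta_3=-\Theta_1-\Theta_2 ,
\]
where $s$ is the time of the frozen motion, are the rates at which the domains $G_i$ gain area through the motion of the loops.

\begin{dfn}
A family $\Gamma_\tau$ of components of level sets of $h_*(\cdot,\tau)$ is an adiabatic trajectory if the following holds.
\begin{enumerate}[label=(\roman*)]
\item There is a compact set in the space $(z,\tau)$ whose section at each $\tau$ is a non-empty subset of $\Gamma_\tau$.
\item The action is constant near each $\tau$ for which $\Gamma_\tau$ is regular.
\item If $\tau_*<\tau''$ and $\Gamma_{\tau_*}$ is a figure eight with $\Theta_1\Theta_2\Theta_3\ne0$, then there is $i$ with $\Theta_i>0$ such that $\Gamma_\tau\subset G_i$ for all $\tau>\tau_*$ close to $\tau_*$.
\end{enumerate}
\end{dfn}

Condition (i) expresses continuity. In particular, on entering $G_i$ the action starts from its limiting value at the boundary of $G_i$.

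Let $X_h$ be the vector field of a Hamiltonian $h$. A Lipschitz curve $z(s)$ is a \emph{$\varrho$-solution} if $|\dot z-X_h(z,\eps s)|\le\varrho$ almost everywhere.

\begin{lemma}
\label{l_sep}
For each compact set $D_0$ and each $\eta>0$ there are a compact set $D$, constants $\sigma,C>0$, and finitely many closed sets (boxes) in the space $(z,\tau)$ with the following property. Let $\|h-h_*\|_{C^3(D\times[\tau',\tau''])}\le\sigma$, $0<\eps\le\sigma$ and $0\le\varrho\le\sigma\eps$.

(a) If a $\varrho$-solution on $[\tau'/\eps,\tau''/\eps]$ starts in $D_0$ and never stays in a box for a time $\eps^{-1/2}$, then its endpoints are $\eta$-close to $\Gamma_{\tau'}$ and $\Gamma_{\tau''}$ for some adiabatic trajectory of $h_*$.

(b) For each $s_0$, the points $z(s_0)$ of the $\varrho$-solutions that stay in a box during $[s_0,s_0+\eps^{-1/2}-1]$ form a set of area at most $C(\varrho+\exp(-\eps^{-1/3}))$.
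\end{lemma}

By a finite covering argument the lemma applies uniformly to compact families of Hamiltonians $h_*$. The set in (b) is closed, jointly with any parameters on which $h$ depends continuously.

\subsection{Estimates between doublings}

In the next two lemmas $H$ satisfies A)--C), the variables $r,J$ are the original (not rescaled) ones in the chart (\ref{ell}) along $\gamma_t$, and $R=1/\eps\to\infty$. For a fixed $C_0$ we consider initial conditions with
\begin{equation}
\label{tube}
R/C_0\le r\le C_0R,\qquad |J|\le C_0R^{1/4}.
\end{equation}

\begin{lemma}
\label{l_tube}
Consider an interval between doublings, each end of which is either fixed or at the distance $\eps^{2\chi}$ from a doubling. Let $a\in\R^4$ have positive components, and let $a\cdot k=0$ for all zeros with $|k|\le3$ in C) that lie in this closed interval. If (\ref{tube}) holds at its beginning, then on this interval $r$ changes by $o(R)$ and $a\cdot J$ changes by $o(R^{1/4})$.
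\end{lemma}

\subsection{Estimates at a doubling}

\begin{lemma}
\label{l_dbl}
Let a doubling occur at $t_0$, and let $\eta>0$. For large $R$, all solutions that satisfy (\ref{tube}) at the moment $t_0-\eps^{2\chi}$, except for a set of measure $O(1/R)$, have at the moment $t_0+\eps^{2\chi}$ the actions $r',J'$ with
\[
r'=2r+o(R),\qquad |J'-(J_4/2,J_1,J_2,J_3)|\le\eta R^{1/4}.
\]
\end{lemma}

\subsection{Estimate of the exceptional set}

\begin{lemma}
\label{l_kac}
Let $F$ be an invertible measure preserving map, $\mathcal R\ge1$ a measurable function, and $q>1$. Let $T,B$ be measurable sets such that $\int_B(1+\ln\mathcal R)<\infty$, $F(T\setminus B)\subset T$, and $\mathcal R\circ F\ge q\mathcal R$ on $T\setminus B$.

(a) The points of $T$ whose forward orbits meet $B$ form a set of finite measure.

(b) Suppose also that $\mathcal R\circ F\le C\mathcal R$, and that $\mathcal R(F^nz)\le Cq^{-n}\mathcal R(z)$ whenever $z,\dots,F^nz\notin T\cup B$. Then for all $z$ outside a set of finite measure $F^nz\in T\setminus B$ for all large $n$.
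\end{lemma}

These four lemmas are proved in Section \ref{s_pl}.

\section{Proof of Theorem \ref{th1}}
\label{s_p1}

\subsection{Acceleration}

Choose the origin of time after $t_1$ and before the first zero listed in C). Let $a^0=(8,10,6,4)$. In the chart along $\gamma_0$ put
\[
T=\{r>R_0,\ a^0\cdot J<r^{1/4}\}
\]
with a large $R_0$. This set is open and has infinite measure.

We follow $a\cdot J$ over one period. Decreasing the components of $a$ can only decrease $a\cdot J$. By Lemma \ref{l_dbl}, a doubling almost preserves $a\cdot J$ if $a$ is replaced with $(2a_4,a_1,a_2,a_3)$. We denote this replacement by an arrow and use the weights
\begin{align*}
(8,10,6,4)\ge(5,10,6,4)\ &\longrightarrow\ (8,5,10,6)\ge(8,5,3,6)\ge(8,5,3,4)\\
&\longrightarrow\ (8,8,5,3)\ge\tfrac34\,a^0 .
\end{align*}
The vectors $(8,10,6,4)$, $(5,10,6,4)$, $(8,5,3,6)$, $(8,5,3,4)$ are orthogonal, in this order, to the four vectors $k$ in C). So Lemma \ref{l_tube} applies with these weights on consecutive intervals, each containing one of the four zeros. It also applies with the weight $(8,8,5,3)$ on the last interval, which contains none.

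Take $\eta$ small in Lemma \ref{l_dbl}. For initial conditions in $T\cap\{R\le r\le2R\}$, outside a set $B_R$ of measure $O(1/R)$, we obtain
\[
r(1)=(4+o(1))\,r(0),\qquad a^0\cdot J(1)\le\big(\tfrac43+\tfrac1{100}\big)\,r(0)^{1/4}<r(1)^{1/4}.
\]
The last inequality holds because $\frac43+\frac1{100}<\sqrt2$. Let $B$ be the union of the sets $B_R$ over $R=2^jR_0$, $j\ge0$. Apply Lemma \ref{l_kac}(a) to the period map, with $\mathcal R=r$ on $T$. Outside a set of finite measure, solutions starting in $T$ remain in $T\setminus B$ at all integer moments, and $r(n+1)/r(n)\to4$. Since $H$ is comparable to $r^2$ in $T$ and changes by a bounded factor within a period, part (b) follows.

\subsection{Openness}

The original orbit at a doubling has no multiplier $1$, so it persists under a small perturbation of $H$. Its monodromy has an invariant symplectic plane with multipliers near $-1$. Minus the monodromy has a smooth real logarithm on this plane, close to the unperturbed one. Floquet theory therefore gives a form (\ref{dbl}) close to the given one. The simple zero of $\nu$, the finitely many non-resonance conditions and the inequality $b>0$ all persist. Thus the perturbed system has a doubling at a nearby moment. Section \ref{s_exp} describes $\gamma_t$ on a neighbourhood of this moment of uniform size, and there are no zeros as in C) in this neighbourhood. On the remaining compact intervals, the elliptic orbits, the simple zeros and the order of the zeros with $|k|\le3$ persist by the implicit function theorem. Hence A)--C) are open conditions.

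\subsection{Choice of the tunes}

It remains to construct one Hamiltonian that satisfies A)--C). The tunes will stay close to the segment $(\rho_1,\frac18,\frac14,\frac12)$, $0\le\rho_1\le\frac1{16}$. On this segment a resonance has the form $k_1\rho_1+(k_2+2k_3+4k_4)/8\in\Z$. Going through $k_1=0,1,2,3$, one finds that the only divisors with $|k|\le3$ that can vanish near the segment are, up to sign, the multiples of $\rho_1$ and
\begin{gather}
2\rho_4-1,\quad 2\rho_4+\rho_1-1,\quad \rho_4+2\rho_3-1,\label{sum}\\
\rho_1-2\rho_4+1,\quad 2\rho_1-\rho_2,\quad 2\rho_2-\rho_3,\quad 2\rho_3-\rho_4 .\label{dif}
\end{gather}
Fix a small $e>0$ and write $\rho_j=2^{j-5}(1+u_je)$ for $j=2,3,4$.

On $(t_1,t_2)$ start with $\rho_1=0$ and $(u_2,u_3,u_4)=(1,2,1)$. First raise $\rho_1$ to $(1+2e)/16$, and then lower $u_4$ to $0$. The first and then the second divisor in (\ref{dif}) change sign.

On $(t_2,t_1+1)$ start with $\rho_1=0$ and $(u_2,u_3,u_4)=(2,1,2)$. Lower $u_4$ to $\frac12$, raise $\rho_1$ to $(1+e)/16$, and lower $u_4$ to $0$. The fourth and then the first divisor in (\ref{dif}) change sign.

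The end of each path is mapped by (\ref{shift}) to the beginning of the other. Now perturb the paths by much less than $e$, keeping this property, so that the following holds. At the end of each path the numbers $1,\rho_1,\rho_2,\rho_3$ are rationally independent. In the interior of each path $\rho_1>0$ and $\rho_4>\frac12$. The paths cross all resonances with $|k|\le4$ transversally and away from their corners. The divisors (\ref{sum}) are then positive in the interior, and C) holds. Short initial and final pieces of the paths may be replaced by those produced by the model (\ref{model}) below.

\subsection{Construction of the Hamiltonian}

Write $\R^{10}=\mathbb C^5$ with coordinates $z_j=\sqrt{2I_j}\,e^{i\theta_j}$, $j=0,\dots,4$. Let $\gamma^0$ be the circle $z_1=\dots=z_4=0$. We look for $H=h^2$ with $h$ of degree one. It is enough to define $h$ near the orbits under consideration. A cut-off extends it to a positive function of degree one, and two extensions can be joined by a segment.

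Near a doubling take
\begin{equation}
\label{model}
h=r+I_4\big(\mu+\cos(2\theta_4-\theta_0)\big)+\frac{I_4^2}{r}+\sum_{j=1}^3\rho_jI_j-2I_1,
\end{equation}
where $r=I_0+I_4/2$ and $\mu=1-(t-t_0)$. This function is smooth and positive near $\gamma^0$. Put $\theta=\theta_0$ and $p+ix=z_4e^{-i\theta_0/2}$. The second term equals $\frac12(\mu+1)p^2+\frac12(\mu-1)x^2$. So a doubling occurs, with $\nu=1-\mu^2$ and $b>0$. Up to dilation, the doubled orbit is the curve
\begin{equation}
\label{curve}
z_0=e^{2i\vte}\cos\psi,\quad z_4=ie^{i\vte}\sin\psi,\quad z_1=z_2=z_3=0,\qquad \vte\bmod2\pi,
\end{equation}
with a small $\psi>0$.

For a closed orbit let $\Delta\in\R$ be the rotation number of the linearised flow in ${\rm Sp}(10,\R)$ over one period, measured in full turns. This is half of the mean Conley--Zehnder index \cite{SZ}. It depends continuously on the linearised flow, it doubles when the orbit is traversed twice, and for an elliptic orbit it equals the sum of the tunes modulo $1$. Take the tunes in $[0,1)$. For the orbit $\gamma^0$ of (\ref{model}) with $t\le t_0$ we have
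\begin{equation}
\label{maslov}
\Delta=\rho_1+\rho_2+\rho_3+\rho_4-1 .
\end{equation}
At $t_0$ this gives $2\Delta=2\rho_1+2\rho_2+2\rho_3-1$. By (\ref{shift}), the doubled orbit satisfies (\ref{maslov}) as well. This is the purpose of the term $-2I_1$.

We pass from one doubling to the next in three steps.

\emph{Step 1.} Increase $\psi$ in (\ref{curve}) to $\pi/2$, and then move the resulting circle to $\gamma^0$ by a path of unitary maps. All these curves are embedded in the sphere $S^9$, and the contact form $\sum I_j\,d\theta_j$ is positive on them. An isotopy of embedded closed curves transverse to a contact structure extends to a contact isotopy \cite[Section 2.6]{Ge}. Equivalently, it extends to an isotopy of symplectic maps of $\R^{10}\setminus\{0\}$ that commute with dilations. Transport $h$ by this isotopy. The doubled orbit becomes $\gamma^0$. The tunes do not change, and by continuity neither does $\Delta$.

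\emph{Step 2.} Suppose that $\gamma^0$ is an elliptic orbit of $h$ with tunes $\rho$, and that (\ref{maslov}) holds. Then $h$ can be deformed, keeping this orbit and its tunes, into
\[
h_\rho=I_0+\sum_{j=1}^4\rho_jI_j-2I_1 .
\]
Indeed, a reparametrisation of $\theta_0$ and a Floquet transformation bring $h$ to the form ${\rm const}\cdot h_\rho$ plus terms of order three in $z_1,\dots,z_4$. The Floquet transformation is given by a loop in ${\rm Sp}(8,\R)$. The class of this loop in $\pi_1({\rm Sp}(8,\R))=\Z$ is the difference of the values of $\Delta$ for $h$ and $h_\rho$, which is zero. So both transformations can be deformed to the identity. It remains to interpolate linearly between the transformed function and $h_\rho$.

\emph{Step 3.} Move $\rho$ in $h_\rho$ along the chosen path. Then use Step 2 in reverse to arrive at the model (\ref{model}) shortly before the next doubling.

Do this for both paths, and reparametrise time near the junctions to make the family smooth. We obtain a periodic Hamiltonian satisfying A)--C). Theorem \ref{th1} is proved.

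\section{Proof of Theorem \ref{th2}}
\label{s_p2}

Let $\vfi_1,\vfi_2$ be the angles on the torus and $I=(I_1,I_2)$ the momenta. Fix a large $M$. For $0\le t\le\frac12$ put
\begin{equation}
\label{metric}
H=\tfrac12\big(I_2-c(t)I_1\big)^2+I_1^2\big(\tfrac12+g(t)^2\cos\vfi_2\big).
\end{equation}
For $\frac12\le t\le1$ use the same formula with the indices $1,2$ exchanged and $t$ replaced by $t-\frac12$. The smooth functions $c,g$ vanish near $t=0$ and $t=\frac12$, and go through five stages:
\begin{enumerate}[label=\arabic*)]
\item $g=0$, and $c$ increases to $M$;
\item $c=M$, and $g$ increases;
\item $c$ decreases to $-M$, with $\dot c<0$ for $|c|<M$, and $g=\frac\pi8(1+c/M^2)$;
\item $c=-M$, and $g$ decreases to $0$;
\item $g=0$, and $c$ returns to $0$.
\end{enumerate}
Since $g^2<\frac12$, the Hamiltonian is a positive definite quadratic form in $I$.

In the first half-period $I_1$ is conserved, and in stages 1) and 5) so is $I_2$. For $R\le|I|\le2R$ put $K=I_1/R$ and $P=I_2/R$. In stages 2)--4) we have a pendulum on the cylinder $(P,\vfi_2)$ with the parameter $K$, to which Lemma \ref{l_sep} applies with $\eps=1/R$ and $\varrho=0$. At both ends of this time interval its level curves are the circles $P={\rm const}$. Let $P$ and $P'$ be the initial and the final values for an adiabatic trajectory. We claim that
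\begin{align}
P'&=mP+\tfrac12(m+1)K\quad\text{if }|P|\le(M-2)|K|,\qquad m=\frac{2M^2+1}{2M^2-1},\label{shear}\\
|P'|&\le\max\big(|P|,(M+1)|K|\big)\quad\text{in all cases}.\label{crude}
\end{align}

By the symmetry $(I,\vfi)\mapsto(-I,-\vfi)$ we may take $K\ge0$. The actions of the upper and lower separatrices are $A_\pm=K(c\pm4g/\pi)$, and $4g/\pi<1$. The rotational curve with a given action outside $[A_-,A_+]$ is regular. If $|P'|>(M+1)K$, the curve with the action $P'$ is regular at all times, so $P=P'$. This proves (\ref{crude}).

Let $K>0$ and $|P|\le(M-2)K$. The trajectory stays below the lower separatrix until the moment in stage 3) when $A_-=P$. In this stage
\[
A_\pm=K\Big(c\Big(1\pm\frac1{2M^2}\Big)\pm\frac12\Big).
\]
The lower rotational domain and the oscillatory domain lose area, and the upper rotational domain gains it. By (iii) the trajectory enters the upper domain, with the action equal to the current value of $A_+$. It stays there, because $A_+$ does not increase afterwards. This gives (\ref{shear}).

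Apply Lemma \ref{l_sep}(b) at all integer moments of the fast time, and use Fubini's and Liouville's theorems. Outside a set of measure at most $C(\eta)R^3\exp(-R^{1/3})$, the triple $(K,P,P')$ of a true solution is $\eta$-close to a triple satisfying (\ref{shear}) and (\ref{crude}). Let $\eta$ tend to zero with $1/R$ so slowly that the lemma applies and this measure is $O(1/R)$.

Let $L_1(I_1,I_2)=(I_1,I_1+I_2)$. For large $R$ and outside the exceptional set, the first half-period takes $I$ to
\[
\alpha L_1I+O(|I|/M),\qquad -1\le\alpha\le1,
\]
with an absolute constant in $O(\cdot)$. For $|I_2|\le(M-3)|I_1|$ this holds with $\alpha=1$, by (\ref{shear}). Otherwise $I_1=O(|I|/M)$, and it follows from (\ref{crude}). The second half-period is described in the same way by $L_2(I_1,I_2)=(I_1+I_2,I_2)$.

Let $B$ consist of the set $\{|I|\le R_0\}$ with a large $R_0$, and of the initial points that are exceptional in one of the half-periods at some dyadic scale. Put $\mathcal R=\max(1,|I|)$. Then $\int_B(1+\ln\mathcal R)<\infty$. Outside $B$ the period map satisfies
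\begin{equation}
\label{cat}
I'=\alpha LI+O(|I|/M),\qquad L=L_2L_1=\begin{pmatrix}2&1\\1&1\end{pmatrix},\qquad |\alpha|\le1 .
\end{equation}

Let $u,v$ be orthonormal coordinates in which $L={\rm diag}(\lambda,\lambda^{-1})$, $\lambda=(3+\sqrt5)/2$. Put $T=\{|v|\le|u|/10\}$. On $T\setminus B$ we have $\alpha=1$. For large $M$ it follows that $I'\in T$ and $|I'|\ge2|I|$ there. Outside $T\cup B$ we have $|I|\le11|v|$, and (\ref{cat}) gives $|v'|\le|v|/2$. So Lemma \ref{l_kac}(b) applies with $q=2$. Outside a set of finite measure, every orbit eventually stays in $T\setminus B$.

On $T\setminus B$ we have, more precisely, $I'=L_MI+o(|I|)$. Here $L_M=L+O(M^{-2})$ is the product of the two linear maps (\ref{shear}). It contracts directions in $T$, so the direction of $I(n)$ converges to its expanding eigendirection. Hence $|I(n+1)|/|I(n)|$ tends to its larger eigenvalue $\lambda_M>2$. Theorem \ref{th2} follows with $\beta=2\ln\lambda_M$.

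\section{Proofs of preliminary estimates}
\label{s_pl}

\subsection{Proof of Lemma \ref{l_sep}}

Along a $\varrho$-solution $|dh/d\tau|\le|\p_\tau h|+\sigma|\nabla h|$. By Gronwall's inequality, $\varrho$-solutions starting in $D_0$ stay in a fixed compact set $D$ if $\sigma$ is small, and $h$ is uniformly Lipschitz in $\tau$ along them.

\emph{Boxes and part (b).} Consider a non-degenerate saddle of $h_*(\cdot,\tau_*)$ with eigenvalues $\pm\Lambda$, and linear coordinates $x,y$ along its eigenvectors. A box is a set $|x|,|y|,|\tau-\tau_*|\le d_0$ on which the entries of the Jacobi matrix of $X_{h_*}$ differ from those of ${\rm diag}(\Lambda,-\Lambda)$ by less than $\Lambda/20$. Choose a sequence of boxes whose interiors cover all non-degenerate saddles.

Part (b) holds for any finite number of boxes if $\sigma$ is small. Indeed, let $(\hat x,\hat y)$ be the difference of two $\varrho$-solutions in a box. Then
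\[
\frac d{ds}(|\hat x|-|\hat y|)\ge\frac\Lambda2(|\hat x|+|\hat y|)-C\varrho\ge\frac\Lambda2(|\hat x|-|\hat y|)-C\varrho .
\]
If $\hat y(s_0)=0$ and both curves stay in the box for a time $S$, then $|\hat x(s_0)|\le C(\varrho+e^{-\Lambda S/2})$. Integration over $y$ gives (b).

\emph{Passage to the limit.} Suppose that for every $j$ part (a) fails with the first $j$ boxes and $\sigma=1/j$. Let $h_j,\eps_j,z_j$ be a counterexample. Pass to a subsequence along which the values of $h_j$ on $z_j$ converge uniformly to a function $\bar h(\tau)$, and the graphs of $z_j$ over $\tau$ converge in the Hausdorff metric to a compact set $Y$.

Each section $Y_\tau$ is non-empty and lies in the level set $h_*=\bar h(\tau)$. Suppose that it meets two components of this set. Cover the level set by two disjoint open sets that separate these components. For large $j$ and slow times near $\tau$, the curve $z_j$ lies in their union, hence in one of them. This is a contradiction. So $Y_\tau$ lies in one component $\Gamma_\tau$, and (i) holds. We shall verify (ii) and (iii), which contradicts the choice of $z_j$. We omit the index $j$.

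\emph{Property (ii).} Near a regular curve let $\mathcal J(z,\tau)$ be the action of the level curve of $h$ through $z$. The function $\p_\tau\mathcal J$ has zero time average over each level curve \cite{AKN}. So there is a function $U$, bounded in $C^1$, whose derivative along $X_h$ is $-\p_\tau\mathcal J$. Along a $\varrho$-solution
\begin{equation}
\label{avg}
\frac d{ds}(\mathcal J+\eps U)=O(\eps^2+\varrho).
\end{equation}
Since $\varrho/\eps\to0$, this gives (ii).

\emph{Property (iii).} Define $E$ as before, but for $h$. Move the origin of $x,y$ to the saddle of $h(\cdot,\tau)$, and put $\xi=|x|+|y|$. We have $|E|\le C\xi^2$ and $|\nabla E|+|\p_\tau E|\le C\xi$, so $|\dot E|\le C\eps\xi$. Let $\vte=\min_i|\Theta_i|/10$. We choose, in this order, a small square $Q=\{|x|,|y|\le d\}$, a short interval $[\tau_*,\tau_*+\tau_0]$, a small $\kappa$, and a large $j$. At $\tau_*$ the curve is close to the figure eight, with $|E|\le\kappa/2$. We follow it while $|E|<\kappa$ and $\tau\le\tau_*+\tau_0$.

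The layer $|E|\le\kappa$ meets the boundary of $Q$ in four short arcs around the separatrices, and the motion is transversal to these arcs. So the motion consists of visits to $Q$ and of excursions along $\ell_1$ or $\ell_2$. An excursion has bounded duration. The part of the integral $\Theta_i$ inside $Q$ is $O(d)$. By continuous dependence on initial conditions, an excursion along $\ell_i$ therefore changes $e=E/\eps$ by $-\Theta_i$, with an error less than $\vte$.

The square lies in a box, so a visit lasts at most $\eps^{-1/2}$. In $Q$ we have
\begin{equation}
\label{hyp}
\frac d{ds}(|x|-|y|)\ge\frac\Lambda2\,\xi-C\eps .
\end{equation}
Hence $\int\xi\,ds\le C(d+\sqrt\eps)$ over a visit, with $C$ independent of $d$. So $e$ varies by less than $\vte$ during a visit. If $|e|>2\vte$ at the entry, then $\xi\ge{\rm const}\cdot\sqrt{\eps|e|}\gg\eps$ during the visit. Also $\xi\ge\big||x|-|y|\big|$. Then (\ref{hyp}) bounds the duration of the visit by $C(1+|\ln(\eps|e|)|)$.

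Let $i_n$ be the number of the loop in the $n$th complete excursion, and $e_n$ the value of $e$ at its end. If $|e_n|>\vte$, then $E$ keeps its sign during the next visit. The curve then stays in one of the four sectors into which the separatrices divide $Q$. A sector with $E<0$ leads to the same loop, and a sector with $E>0$ leads to the other one. Thus
\begin{gather*}
|e_{n+1}-e_n+\Theta_{i_{n+1}}|\le2\vte,\\
i_{n+1}=i_n\ \Rightarrow\ e_n\le\vte,\qquad i_{n+1}\ne i_n\ \Rightarrow\ e_n\ge-\vte .
\end{gather*}
There are three cases.

If $\Theta_1,\Theta_2<0$, then $e_n$ increases, and the curve can leave the layer only into $G_3$. If $\Theta_1,\Theta_2>0$, then $e_n$ decreases, and the curve can leave only into $G_1$ or $G_2$.

Up to numbering, the remaining case is $\Theta_1<0<\Theta_2$. If $i_n=i_{n+1}=2$, then $e_{n+1}\le3\vte-\Theta_2<-\vte$, so $i_{n+2}=2$. If $i_n=2$ and $i_{n+1}=1$, then $e_{n+1}\ge|\Theta_1|-3\vte>\vte$, so again $i_{n+2}=2$. Hence the sequence $i_n$ consists of a block of ones, an alternating block and a block of twos, some of which may be empty. In the first block $e_n$ increases and, except for the last term, does not exceed $\vte$. No exit is possible there. In the second block $e_n$ is bounded from below by a constant, and changes in two steps by $\Theta_3$ with an error at most $4\vte$. An exit there leads into $G_3$ and requires $\Theta_3>0$. In the third block $e_n$ decreases, and an exit leads into $G_2$.

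So in all cases an exit leads into a domain with $\Theta_i>0$. Moreover, any interval of length $\vte$ contains a bounded number of the values $e_n$. The total time spent in the layer is therefore at most
\[
C\eps^{-1/2}+C\sum_{1\le n\le\kappa/(\eps\vte)}\big(1+|\ln(\eps\vte n)|\big)\le C\eps^{-1/2}+C\eps^{-1}\kappa|\ln\kappa| ,
\]
with $C$ independent of $\kappa$. For small $\kappa$ the exit does occur before $\tau_*+\tau_0$.

In the limit $j\to\infty$ we find that $\Gamma_\tau$ lies in a domain with $\Theta_i>0$ at some moment $\tau\le\tau_*+C\kappa|\ln\kappa|$. By (ii), the area between $\Gamma_\tau$ and the separatrix then increases. So $\Gamma_\tau$ stays in this domain until $\tau_*+\tau_0$. Letting $\kappa\to0$ we get (iii).

\subsection{Proof of Lemma \ref{l_tube}}

In rescaled variables (\ref{tube}) means that $r$ is of order $1$ and $w=O(\delta)$. We estimate the motion as long as these relations hold with larger constants. The result shows that they hold on the whole interval. We omit the factors $\eps^{-1/100}$ discussed at the end of Section \ref{s_exp}.

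In the moving chart the Hamiltonian is $H+\eps G$. One step of Birkhoff normalisation removes the terms of $H$ that are cubic in $w$, except for the harmonics whose divisors vanish on the interval. These harmonics commute with $a\cdot J$. A further canonical transformation, $O(\eps)$-close to the identity, removes the terms of $G$ that are linear in $w$, and makes the term of order zero independent of $\theta$. It involves only the divisors $l\ne0$ and $l\pm\rho_j$, and leaves a remainder $O(\eps^2)$. The two transformations change $J$ by $O(\delta^3+\eps\delta)$ and $r$ by $O(\eps)$.

Now $\dot r=O(\delta^3)=O(\eps^{9/8})$, which proves the assertion about $r$. Let $H_4$ and $G_2$ be the parts of $H$ and $G$ of degrees four and two in $w$. Then
\[
\frac d{ds}\,a\cdot J=\{a\cdot J,\ H_4+\eps G_2\}+O(\delta^5+\eps\delta^3+\eps^2\delta).
\]
Over a time $O(1/\eps)$ the remainder contributes $O(\delta^2\eps^{1/8})$.

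Expand the bracket in monomials $W=e^{il\theta}w^\alpha\bar w^{\alpha'}$ of degree $d=4$ or $d=2$. Only monomials with $k=\alpha-\alpha'\ne0$ occur. Their coefficients are smooth functions of $r,t$, and together with their first derivatives they are $O((1+|l|)^{-3})$. The equations of motion give
\[
\dot W=i\Omega r\,(k\cdot\rho+l)\,W+O\big((1+|l|)\,\delta^{d+1}\big).
\]
The zeros of $k\cdot\rho+l$ are simple, so the time during which $|k\cdot\rho+l|\le\sqrt\eps$ is $O(\eps^{-1/2})$. On the rest of the interval express $W$ through $\dot W$ and integrate by parts. After summation over $l$, the monomials of degree $d$ contribute
\[
O\big(\delta^d\eps^{-1/2}+\delta^{d+1}\eps^{-1}|\ln\eps|\big),
\]
with an additional factor $\eps$ for $d=2$. So $a\cdot J$ changes by $O(\delta^2\eps^{1/8}|\ln\eps|)$. With the omitted factor this is still $o(\delta^2)$, and $R\delta^2=R^{1/4}$.

\subsection{Proof of Lemma \ref{l_dbl}}

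We use the normal form of Section \ref{s_exp}. As long as $w=O(\eps^\chi)$, its remainder contributes $O(\eps^{30})$ to the equations of motion. So $r,J_1,J_2,J_3$ change by $O(\eps^{29})$. Freeze them in $Z$ at their values at any chosen moment. For each $\zeta\in[\delta^{2/3},\eps^\chi]$ the pair $(X,P)$ in (\ref{scal}) is then an $\eps^{20}$-solution for the Hamiltonian (\ref{pitch}), with the small parameter $\eps/\zeta^3\le\eps^{1/4}$. The estimates below keep $(X,P)$ bounded, so the bound $w=O(\eps^\chi)$ persists.

Let $\mathcal J$ be the action of the closed level curve of $Z$ through $(x,p)$. In the variables $(X,P)$ it equals $\mathcal J/\zeta^3$. At the moments $t_0\pm\eps^{2\chi}$ we have to compare it with the variables of the chart (\ref{ell}). At these moments the terms of $Z$ that contain $J_j$ or $\eps$ change the position and the Hessian of the minimum by $O(\delta^2\eps^{-1/100})$. The remainder changes the closed orbit and its linearisation by $O(\eps^{20})$. Near a minimum, the action differs from the action of the linearised system by terms of order three. Hence, when the actions are $O(\delta^2)$, the vector $J$ equals $(J_1,J_2,J_3,\mathcal J)$ at the first moment and $(\mathcal J,J_1,J_2,J_3)$ at the second, with the error $O(\delta^3\eps^{-1/100})=o(\delta^2)$. Along the doubled orbit $\theta$ increases by $4\pi$, so $r'=2r+o(1)$. It remains to show that $\mathcal J$ is halved.

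Put $\zeta_0=C_1\delta^{2/3}$. Take the constant $C_1$ so large that $C_0/C_1^3$ is much smaller than the action of a separatrix loop of $h_*$ at $\tau=1$.

Divide the set $\zeta_0^2\le|t-t_0|\le\eps^{2\chi}$ into $O(|\ln\eps|)$ intervals, each contained in a set $\zeta^2\le|t-t_0|\le2\zeta^2$. On such an interval a solution with $\mathcal J\le2C_0\delta^2$ moves near a uniformly non-degenerate minimum of (\ref{pitch}). There the action is a smooth function that generates a smooth action of the circle, including at the minimum itself \cite{CV}. So (\ref{avg}) holds uniformly, and $\mathcal J/\zeta^3$ changes by $O(\eps/\zeta^3)$. The total change of $\mathcal J$ on all these intervals is $O(\eps|\ln\eps|)=o(\delta^2)$.

On the interval $|t-t_0|\le\zeta_0^2$ apply Lemma \ref{l_sep} with $\zeta=\zeta_0$ and $-1\le\tau\le1$. For $\tau\le0$ all level curves of $h_*$ except the origin are regular. For $\tau>0$ there is a symmetric figure eight, with $\Theta_1=\Theta_2>0$ and $\Theta_3<0$.

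Consider an adiabatic trajectory with initial action $j$, where $0<j\le2C_0/C_1^3$. It reaches the figure eight at some $\tau\in(0,1)$ and enters one of the loops with the action $j/2$, which it then keeps. An adiabatic trajectory that starts at the origin is never on a curve surrounding the origin, by (ii) applied backwards in time. So for $\tau>0$ it lies on or inside the figure eight. By (iii) and (ii) it lies inside a loop for all $\tau>0$, with a constant action. This action is zero, since the loops shrink to a point as $\tau\to0$. In both cases the action is halved.

By Lemma \ref{l_sep}(a), $\mathcal J$ is halved up to an arbitrarily small multiple of $\delta^2$, unless the solution makes a long stay in a box. In that case, at one of $O(1/\eps)$ prescribed moments the point $(X,P)$ belongs to the set of Lemma \ref{l_sep}(b) for the current values of $r,J_1,J_2,J_3$. This set has area $O(\eps^{20})$, and the other rescaled variables range over a bounded domain. By Fubini's and Liouville's theorems such solutions have rescaled measure $O(\eps^{19})$. In the original variables their measure is $O(R^5\eps^{19})=O(1/R)$.

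\subsection{Proof of Lemma \ref{l_kac}}

(a) If the orbit of $z\in T$ meets $B$ for the first time at the step $n$, then $\mathcal R(F^nz)\ge q^n$. So the measure of such points is at most $\sum_{n\ge0}\mes(B\cap\{\mathcal R\ge q^n\})$, which is finite.

(b) Since $\mathcal R\ge1$, an orbit cannot stay outside $T\cup B$ forever. So an orbit that meets $B$ only finitely many times eventually stays in $T\setminus B$. Let $S$ be the invariant set of points whose forward orbits meet $B$ infinitely often. We have to show that $\mes S<\infty$.

The first return map $F_B$ of $S\cap B$ is injective and preserves measure. As $\mes B<\infty$, it is onto up to a null set. Hence almost every point of $S$ lies on an orbit segment between two consecutive visits to $B$. This gives Kac's formula $\mes S=\int_{S\cap B}n(z)$, where $n(z)$ is the return time.

Between two visits the orbit is first outside $T$ and then inside $T$. The first part has at most $C(1+\ln\mathcal R(z))$ steps. The second part has at most $\ln\mathcal R(F_Bz)/\ln q$ steps. Both bounds are integrable over $S\cap B$, because $F_B$ preserves measure. So $\mes S<\infty$.

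\begin{thebibliography}{99}
\bibitem{AKN} V.I. Arnold, V.V. Kozlov, A.I. Neishtadt, \emph{Mathematical Aspects of Classical and Celestial Mechanics}, 3rd ed., Springer, 2006.
\bibitem{CV} Y. Colin de Verdi\`ere, J. Vey, Le lemme de Morse isochore, \emph{Topology} 18 (1979), 283--293.
\bibitem{GNO} Y. Gao, A. Neishtadt, A. Okunev, On phase at a resonance in slow-fast Hamiltonian systems, arXiv:2212.13293.
\bibitem{Ge} H. Geiges, \emph{An Introduction to Contact Topology}, Cambridge University Press, 2008.
\bibitem{GRT} V. Gelfreich, V. Rom-Kedar, D. Turaev, Oscillating mushrooms: adiabatic theory for a non-ergodic system, \emph{J. Phys. A} 47 (2014), 395101.
\bibitem{GT} V. Gelfreich, D. Turaev, Unbounded energy growth in Hamiltonian systems with a slowly varying parameter, \emph{Comm. Math. Phys.} 283 (2008), 769--794.
\bibitem{IN} A.P. Itin, A.I. Neishtadt, Fermi acceleration in time-dependent rectangular billiards due to multiple passages through resonances, \emph{Chaos} 22 (2012), 026119.
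\bibitem{KZ} D. Karagulyan, J. Zhou, Exponential Fermi acceleration in a switching billiard, arXiv:2110.11530.
\bibitem{M} K.R. Meyer, Generic bifurcation of periodic points, \emph{Trans. Amer. Math. Soc.} 149 (1970), 95--107.
\bibitem{N} A. Neishtadt, Averaging method for systems with separatrix crossing, \emph{Nonlinearity} 30 (2017), 2871--2917.
\bibitem{PT} T. Pereira, D. Turaev, Fast Fermi acceleration and entropy growth, \emph{Math. Model. Nat. Phenom.} 10 (2015), no.~3, 31--47.
\bibitem{SZ} D. Salamon, E. Zehnder, Morse theory for periodic solutions of Hamiltonian systems and the Maslov index, \emph{Comm. Pure Appl. Math.} 45 (1992), 1303--1360.
\bibitem{STR} K. Shah, D. Turaev, V. Rom-Kedar, Exponential energy growth in a Fermi accelerator, \emph{Phys. Rev. E} 81 (2010), 056205.
\bibitem{SS} K.R. Symon, A.M. Sessler, Methods of radio frequency acceleration in fixed field accelerators with applications to high current and intersecting beam accelerators, in: \emph{CERN Symposium on High Energy Accelerators and Pion Physics}, vol.~1, 1956.
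\bibitem{Z} J. Zhou, A rectangular billiard with moving slits, arXiv:1907.11756.
\end{thebibliography}
\end{document}
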